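# Optimal local law for β-ensembles with general potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Stieltjes transform of a β-ensemble on the line has Gaussian tails on the scale $1/(N\eta)$ around its mean, for every weight and every $\beta>0$. For all real analytic potentials, and for smooth potentials of finite type, the mean is within $C/(N\eta)$ of its equilibrium value. The optimal local law therefore holds in the whole upper half-plane, with no assumption on the number of cuts or on criticality. For Hölder potentials it holds up to a factor $\log N$. For general smooth potentials some loss is unavoidable, and the factor $\log N$ is attained when $\beta\ne2$. As consequences, we obtain rigidity of order $\log N$ for the counting function and, in the bulk, a logarithmically correlated central limit theorem.

## 1. Introduction

Given $\beta>0$ and a Radon measure $\omega$ on $\mathbb R$, the β-ensemble with weight $\omega$ is the law
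$$
d\mathbb P=\frac1{Z_N}\prod_{k<l}|\lambda_k-\lambda_l|^\beta\prod_{k=1}^N\omega(d\lambda_k), \tag{1.1}
$$
defined whenever $0<Z_N<\infty$. In the classical case $\omega=e^{-\beta NV(x)/2}dx$, the empirical measure $\hat\mu=N^{-1}\sum\delta_{\lambda_k}$ approaches the equilibrium measure $\mu_V$. For $z=E+i\eta\in\mathbb C_+$, let
$$
s_N(z)=\int\frac{d\hat\mu(x)}{x-z},\qquad m_V(z)=\int\frac{d\mu_V(x)}{x-z}.
$$
Bourgade, Mody and Pain [BMP] considered analytic $V$ such that $\mu_V$ has a positive density on one interval $(A,B)$, with square root edges, and such that the effective potential has no other minimum. For small $\eta$ and $A-\eta\le E\le B+\eta$, they proved
$$
\mathbb E|s_N(z)-m_V(z)|^q\le\frac{(Cq)^{q/2}}{(N\eta)^q}+\frac{(Cq)^q}{N^q|z-A|^{q/2}|z-B|^{q/2}}.
$$
Beyond the edges their bound is $(Cq)^{2q}/(N\eta)^q$.

This paper asks which potentials satisfy the estimate with the first term alone, at all $z$. The fluctuations of $s_N$ turn out to require no hypothesis, while its mean requires a mild one that cannot be dropped.

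### 1.1 Optimal local law

**Theorem 1.1.** *For every $\beta>0$, $N\ge1$, weight $\omega$, $z\in\mathbb C_+$ and $\gamma\in\mathbb C$,*
$$
\mathbb E\exp\Big(N\eta\operatorname{Re}\big[\gamma(s_N(z)-\mathbb Es_N(z))\big]\Big)\le\exp\big(\pi|\gamma|+|\gamma|^2/\beta\big).
$$
*In particular, $\|s_N(z)-\mathbb Es_N(z)\|_{L^q}\le C(1+\sqrt{q/\beta})/(N\eta)$ for all $q\ge1$, with an absolute constant $C$.*

From now on $\beta$ is fixed and $\omega=e^{-\beta NV/2}dx$. Let $S=\operatorname{supp}\mu_V$ and $U(z)=\int\log|z-x|\,d\mu_V(x)$. We add a constant to $V$ so that the effective potential $\zeta=V/2-U$ is nonnegative and vanishes on $S$. For smooth $V$, put
$$
Q(x)=\frac{V'(x)^2}4-\int\frac{V'(x)-V'(y)}{x-y}\,d\mu_V(y).
$$
Then $\mu_V$ has density $\varrho_V=\pi^{-1}\sqrt{\max(-Q,0)}$, and $Q=(\zeta')^2$ outside $S$ (see [DKM] and Section 4.2). We use two assumptions.

- **(A1)** $V$ is locally $\alpha$-Hölder for some $\alpha\in(0,1)$, and $\liminf_{|x|\to\infty}V(x)/(2\log|x|)>1$.
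- **(A2)** (Finite type.) $V$ is $C^\infty$, and $Q$ has no zero of infinite order in $\{\zeta=0\}$.

Every real analytic $V$ satisfies (A2), because $Q$ is then analytic and not identically zero. Several cuts, interior zeros of the density, singular edges and the birth of a cut are thus all allowed. Smooth regular potentials with any number of cuts also satisfy (A2).

**Theorem 1.2.** *Assume (A1) and (A2). There is $C$ such that, for all $N$ with $Z_N<\infty$, all $q\ge1$ and all $z\in\mathbb C_+$,*
$$
\mathbb E|s_N(z)-m_V(z)|^q\le\frac{(Cq)^{q/2}}{(N\eta)^q}.
$$

In view of Theorem 1.1, this amounts to the boundedness of
$$
B_N=\sup_{z\in\mathbb C_+}N\eta\,|\mathbb Es_N(z)-m_V(z)|.
$$
The next two results describe what happens without (A2).

**Theorem 1.3.** *Assume (A1). For every $D>0$ there is $C$ such that, for large $N$,*
$$
\mathbb P\Big(\sup_{z\in\mathbb C_+}N\eta\,|s_N(z)-m_V(z)|>C\log N\Big)\le N^{-D}.
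$$
*In particular $B_N=O(\log N)$.*

**Theorem 1.4.** *For every $\beta>0$ there is a $C^\infty$ potential satisfying (A1) for which $B_N$ is unbounded. If $\beta\neq2$, it can be chosen so that $B_N\ge c\log N$ for all large $N$.*

Theorem 1.2 yields rigidity at all energies simultaneously.

**Corollary 1.5.** *Assume (A1) and (A2). For every $D>0$ there is $C$ such that, for large $N$,*
$$
\mathbb P\Big(\sup_{E\in\mathbb R}\big|\#\{k:\lambda_k\le E\}-N\mu_V((-\infty,E])\big|>C\log N\Big)\le N^{-D}.
$$

### 1.2 Logarithmically correlated field

With $\arg\in(-\pi,\pi]$, define
$$
L_N(z)=\sum_k\log(z-\lambda_k)-N\int\log(z-x)\,d\mu_V(x).
$$
We call $\Omega=\{Q<0\}=\{\varrho_V>0\}$ the bulk.

**Theorem 1.6.** *Assume (A1) and (A2). Let $E_1,\dots,E_n$, possibly depending on $N$, stay in a compact subset of $\Omega$. Suppose that the limits*
$$
a_{jl}=\lim_{N\to\infty}\frac{\log(|E_j-E_l|\vee N^{-1})}{-\log N}
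$$
*exist. Then the real and imaginary parts of $\sqrt{\beta/\log N}\,(L_N(E_j))_{j\le n}$ converge jointly in law to two independent centered Gaussian vectors with covariance $(a_{jl})$.*

The proof also gives the exponential moments of $L_N$ at distance $1/N$ from the axis up to constant factors, for particles confined to a large interval (Proposition 4.1).

Two points are left open. Unlike the one-cut result of [BMP], Theorem 1.6 does not reach the edges. Also, we do not know whether $B_N$ can be of order $\log N$ for a smooth potential when $\beta=2$.

### 1.3 Related works

*Local laws and rigidity.* Rigidity with errors $N^\varepsilon$ was proved in [BEY] for one cut, and in [Li] in the bulk for several cuts. The closest result to ours is [BMP], whose authors expected their results to extend to smooth potentials. Their method has since been applied to Freud weights [DMP], to one-cut analytic potentials with $\beta\to0$ [DLP], and to the Sine$_\beta$ process, with explicit dependence on $\beta$ [BSZ]. Peilen [P] proved a different local law, on the energy, in the bulk of multi-cut noncritical ensembles. Global fluctuations in multi-cut and critical cases are studied in [S, BLS]. For $\beta=2$, concentration for arbitrary weights follows from the determinantal structure [BD]. We know of no such estimate for general $\beta$.

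*Singular linear statistics.* For regular one-cut analytic potentials, the central limit theorem for $L_N$ is in [BMP], and exponential moments at distance $(\log N)^C/N$ from the axis are in [BLZ]. Fisher–Hartwig asymptotics are known for $\beta=2$ with several cuts [CFWW], and for the circular ensemble [CMNN].

*Methods.* Section 2 rests on the discrete Prékopa–Leindler inequality of [KL, HKS]. Discrete inequalities of this kind give log-concavity of particle positions in discrete log-gases [BKM]. Here we apply one to counting functions, which makes the weight cancel. Splitting a superposition into odd and even points is familiar from [FR], and Lemma 2.1 is a quantitative form of discrete midpoint convexity [M]. Section 3 adapts a classical argument for Fekete points [ST]; see [A] for its use with random points and [T] for a recent deterministic version. Section 4 follows Johansson's method of tilted loop equations [J].

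### 1.4 Outline of the paper

Section 2 proves Theorem 1.1. Section 3 proves Theorem 1.3, by showing that the particles form a good set of interpolation nodes.

The remaining task is to remove the logarithm from $B_N$. The loop equation alone cannot do so, because it does not determine how the particles are shared between the cuts. Section 4 provides this information through exponential moments of $L_N$. Section 5 treats the zeros of $Q$ by a blow-up argument and completes the proof of Theorem 1.2. Section 6 proves Corollary 1.5 and Theorem 1.6, and Section 7 proves Theorem 1.4.

**Notation.** Constants $c,C>0$ may change from line to line and never depend on $N$. We write $P_t(x)=t/(\pi(x^2+t^2))$ and $\phi[x,y]=(\phi(x)-\phi(y))/(x-y)$.

## 2. Concentration for an arbitrary weight

We use the following inequality ([KL] for $n=1$, [HKS, Theorem 1.2] in general). Suppose that $f_1,\dots,f_4:\mathbb Z^n\to[0,\infty)$ satisfy
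$$
f_1(x)f_2(y)\le f_3\big(\lfloor\tfrac{x+y}2\rfloor\big)f_4\big(\lceil\tfrac{x+y}2\rceil\big)\quad\text{for all }x,y, \tag{2.1}
$$
with rounding taken coordinatewise. Then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$.

### 2.1 Interlacing two configurations

For a finite set $X\subset\mathbb R$, let $h_X(x)=\#(X\cap(-\infty,x])$, and let $\Delta(X)$ be the product of the pairwise distances in $X$. If $X$ and $Y$ have $N$ points each, then $\lfloor(h_X+h_Y)/2\rfloor$ and $\lceil(h_X+h_Y)/2\rceil$ are the counting functions of two $N$-point sets $X_-$ and $X_+$. These are the points of even and of odd rank in the multiset $X\cup Y$.

**Lemma 2.1.** *With $u=h_X-h_Y$,*
$$
\Delta(X)\Delta(Y)\le\Delta(X_-)\Delta(X_+)\,e^{-\mathcal D(u)/8},\qquad \mathcal D(u)=\iint\frac{(|u(x)-u(y)|-1)_+^2}{(x-y)^2}\,dx\,dy.
$$

*Proof.* Put $u_-=\lfloor u/2\rfloor$ and $u_+=\lceil u/2\rceil$. Then $h_{X_\pm}=h_X-u_\mp$ and $h_Y=h_X-u_--u_+$. For the bilinear form $\langle f,g\rangle=\iint_{s\ne t}\log|s-t|\,df(s)\,dg(t)$ we have $2\log\Delta(X)=\langle h_X,h_X\rangle$. Hence
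$$
\log\frac{\Delta(X_-)\Delta(X_+)}{\Delta(X)\Delta(Y)}=-\langle u_-,u_+\rangle.
$$
The jumps of $u$ are $\pm1$, so $du_-$ and $du_+$ have no common atom. Both have total mass zero.

For $s<t$, the integral of $(x-y)^{-2}$ over $-R<x<s$, $t<y<R$ equals $-\log(t-s)+\log(R/2)+o(1)$ as $R\to\infty$. Integrating against $du_-\otimes du_+$ gives
$$
-\langle u_-,u_+\rangle=\frac12\iint\frac{(u_-(x)-u_-(y))(u_+(x)-u_+(y))}{(x-y)^2}\,dx\,dy.
$$
The two factors in the numerator are integers with sum $m=u(x)-u(y)$, and they differ by at most one. Their product is therefore at least $(m^2-1)_+/4\ge(|m|-1)_+^2/4$. ∎

**Proposition 2.2.** *Let $f\in C^1(\mathbb R)$ be real and bounded. Let $w\ge0$ be such that*
$$
\Big|\int uf'\Big|\le\iint|u(x)-u(y)|\,w(x,y)\,dx\,dy
$$
*for all compactly supported step functions $u$. Put $w_1=\iint w$ and $w_2=\iint(x-y)^2w^2$. Then, for every weight, $\xi=\sum f(\lambda_k)$ satisfies $\mathbb Ee^{\xi-\mathbb E\xi}\le e^{w_1+2w_2/\beta}$.*

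*Proof.* Let $Z(f)=\int\Delta^\beta e^{\sum f(\lambda_k)}d\omega^{\otimes N}$. We claim that
$$
Z(f)Z(-f)\le e^{w_1+2w_2/\beta}Z(0)^2. \tag{2.2}
$$
This suffices, because $\mathbb Ee^{-\xi}\ge e^{-\mathbb E\xi}$. It is enough to prove (2.2) for finitely supported $\omega$. Weak approximation then gives it for compactly supported $\omega$, and monotone convergence gives it in general.

Let $\omega$ have $n$ atoms. Encode each $N$-point set $X$ of atoms by the vector in $\mathbb Z^n$ of the values of $h_X$ at the atoms. At this vector define
$$
f_3=f_4=\Delta(X)^\beta\prod_{x\in X}\omega(\{x\}),\qquad f_1=f_3\,e^{\sum_Xf},\qquad f_2=f_3\,e^{-\sum_Xf}.
$$
All four functions are zero at other vectors. By the Cauchy–Schwarz inequality,
$$
\sum_Xf-\sum_Yf=-\int uf'\le w_1+\sqrt{w_2\mathcal D(u)}\le w_1+\frac{2w_2}\beta+\frac\beta8\mathcal D(u).
$$
The product of the $\omega$-masses is the same for $(X,Y)$ as for $(X_-,X_+)$. Lemma 2.1 thus gives (2.1), up to the factor $e^{w_1+2w_2/\beta}$, and (2.2) follows. ∎

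### 2.2 Proof of Theorem 1.1

By translation, assume $E=0$. The function $f(x)=\operatorname{Re}[\gamma\eta/(x-i\eta)]$ satisfies $\int f'=0$ and $|f'|\le\pi|\gamma|P_\eta$. Hence
$$
\int uf'=\iint(u(x)-u(y))f'(x)P_\eta(y)\,dx\,dy,
$$
and we may take $w=\pi|\gamma|P_\eta(x)P_\eta(y)$. From $\int P_sP_t=1/(\pi(s+t))$ and $\int x^2P_sP_t=st/(\pi(s+t))$ we get
$$
\iint(x-y)^2P_s(x)P_s(y)P_t(x)P_t(y)\,dx\,dy=\frac{2st}{\pi^2(s+t)^2}.
$$
So $w_1=\pi|\gamma|$ and $w_2=|\gamma|^2/2$, which gives the first claim. For $|\gamma|=1$, the variable in the exponential therefore exceeds $\pi+r$ with probability at most $e^{-\beta r^2/4}$. The moment bound follows. ∎

The same computation applies to
$$
\xi=\operatorname{Re}\Big[\gamma\sum_k\big(\log(i-\lambda_k)-\log(i\eta-\lambda_k)\big)\Big],\qquad 0<\eta\le1,
$$
with $w=\pi|\gamma|\int_\eta^1P_t(x)P_t(y)\,dt/t$. Here $w_1=\pi|\gamma|\log(1/\eta)$ and $w_2\le2|\gamma|^2\log(1/\eta)$. Therefore
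$$
\log\mathbb Ee^{\xi-\mathbb E\xi}\le(\pi|\gamma|+4|\gamma|^2/\beta)\log(1/\eta), \tag{2.3}
$$
and likewise at any other $E$.

## 3. Local law up to a logarithm

### 3.1 Preliminaries

Assume (A1). Then $S$ is compact, $U$ is continuous on $\mathbb C$, and $\zeta$ can be normalized as in the introduction [ST, Chapter I]. Moreover $\zeta(x)\ge c\log|x|$ for large $|x|$. Fix $K=[-b,b]$ such that $\zeta\ge1$ outside $(-b,b)$. Put $W=e^{-NV/2}$ and $\eta_0=N^{-1/\alpha}$.

We first show that
$$
|U(z)-U(x)|\le C|z-x|^\alpha\qquad(x\in\mathbb R,\ z\in\mathbb C). \tag{3.1}
$$
For real $|h|\le1$ and $x\in S$, we have $U(x+h)\le V(x+h)/2\le U(x)+C|h|^\alpha$. The function $U(\cdot+h)-U$ is subharmonic outside $S$ and vanishes at infinity, so this bound holds everywhere. Since $U(x)=\log(1+|x|)+O(1)$, we obtain (3.1) for real $z$. The Poisson formula extends it to complex $z$.

For a polynomial $T$ of degree at most $N$, let $\|T\|=\max_S|T|e^{-NU}$. The maximum principle gives the Bernstein–Walsh inequality
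$$
|T|\le\|T\|e^{NU}\ \text{on }\mathbb C,\qquad\text{hence}\qquad|T|W\le\|T\|e^{-N\zeta}\ \text{on }\mathbb R. \tag{3.2}
$$
If $T$ is monic of degree $N-1$, then
$$
\|T\|\ge1/b,\qquad\int_K|TW|^\beta\ge c\,\eta_0\|T\|^\beta. \tag{3.3}
$$
For the first bound, apply (3.2) to $zT(z)$ and let $z\to\infty$. For the second, let $x_*\in S$ achieve $\|T\|$. By (3.1) and (3.2), $|T|\le C|T(x_*)|$ on the disc of radius $\eta_0$ around $x_*$. Cauchy's estimate then gives $|T(x)|\ge|T(x_*)|/2$ for $|x-x_*|\le c\eta_0$. On this interval we also have $W(x)\ge cW(x_*)$.

### 3.2 Interpolation at the particles

**Proposition 3.1.** *For every $D>0$ there is $C$ such that, for large $N$, the following holds with probability at least $1-N^{-D}$. We have $N\zeta(\lambda_j)\le C\log N$ for all $j$, so that all particles lie in $K$, and*
$$
|\operatorname{Re}L_N(z)|\le C\log N\quad\text{whenever }\operatorname{dist}(z,K)\ge\eta_0.
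$$

*Proof.* Let $p(z)=\prod_k(z-\lambda_k)$ and $p_j(z)=p(z)/(z-\lambda_j)$. Given the other particles, $\lambda_j$ has density proportional to $|p_jW|^\beta$. By (3.2) and (3.3),
$$
\mathbb P\big(|p_jW|(\lambda_j)\le\varepsilon\|p_j\|\big)\le\frac C{\eta_0}\int\min(\varepsilon,e^{-N\zeta})^\beta\le\frac{C\varepsilon^{\beta/2}}{\eta_0}\int e^{-\beta N\zeta/2}.
$$
The last integral is bounded for large $N$. So, with the required probability,
$$
|p_jW|(\lambda_j)\ge N^{-C}\|p_j\|\quad\text{for all }j. \tag{3.4}
$$
Comparison with (3.2) gives the bound on $\zeta(\lambda_j)$.

Let $T$ be the monic polynomial whose zeros are the $k/N$-quantiles of $\mu_V$, for $1\le k<N$. The counting function of these zeros differs from that of $N\mu_V$ by at most one. Integration by parts therefore gives
$$
\big|\log|T(z)|-NU(z)\big|\le C\log N\quad\text{when }\operatorname{dist}(z,K)=\eta_0. \tag{3.5}
$$
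Since $|T(x)|\le|T(x+i\eta_0)|$, this and (3.1) yield $\|T\|\le N^C$.

Lagrange's formula, with (3.2) and (3.4), now reads
$$
\frac{T(z)}{p(z)}=\sum_j\frac{c_j}{z-\lambda_j},\qquad|c_j|=\frac{|TW|(\lambda_j)}{|p_jW|(\lambda_j)}\le\frac{N^C}{\|p_j\|}.
$$
Take $z$ with $\operatorname{dist}(z,K)=\eta_0$. By (3.3) we have $|T(z)/p(z)|\le N^C$, so (3.5) gives $\operatorname{Re}L_N(z)\ge-C\log N$.

On the other hand $\sum c_j=1$, so $\|p_j\|\le N^C$ for some $j$. Applying (3.2) to this $p_j$ gives $\operatorname{Re}L_N(z)\le C\log N$. Finally, $\operatorname{Re}L_N$ is harmonic outside $K$ and vanishes at infinity. The maximum principle extends both bounds to $\operatorname{dist}(z,K)\ge\eta_0$. ∎

*Proof of Theorem 1.3.* We work on the event of Proposition 3.1. Since $L_N'=-N(s_N-m_V)$, the gradient estimate for harmonic functions gives the claim for $\eta\ge\eta':=2\eta_0$.

For $\eta<\eta'$, the Stieltjes transform $s$ of any positive measure satisfies
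$$
\eta\,|s(E+i\eta)-s(E+i\eta')|\le\eta'\operatorname{Im}s(E+i\eta').
$$
Moreover $N\eta'|m_V(E+i\eta')|\le C$, by (3.1) and the gradient estimate. So $N\eta|s_N(z)|$ and $N\eta|m_V(z)|$ are both at most $C\log N$. The bound on $B_N$ follows because $\eta|s_N-m_V|\le2$ always. ∎

## 4. Exponential moments above the axis

In this section $V$ is $C^\infty$ and satisfies (A1), and $N$ is large. From here until the end of Section 7.1, we condition on all particles lying in $K$. In other words, we take $\omega=W^\beta\mathbf 1_Kdx$. By Proposition 3.1, this changes probabilities by $O(N^{-D})$ for every $D$, and changes $B_N$ by $o(1)$.

### 4.1 Preliminaries

Let $\sigma$ be a finite signed measure with Stieltjes transform $G_\sigma$. For a real function $\theta\in C^2(\mathbb R)$ supported in an interval $I$, put $H\theta(t)=\mathrm{p.v.}\int\theta(x)(t-x)^{-1}dx$. The Helffer–Sjöstrand formula gives
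$$
\Big|\int\theta\,d\sigma\Big|+\Big|\int H\theta\,d\sigma\Big|\le C\|\theta''\|_\infty\iint_{I\times(0,|I|)}y\,|G_\sigma(x+iy)|\,dx\,dy. \tag{4.1}
$$
To see this, apply Green's formula in $\mathbb C_+$ to $(\theta(x)+iy\theta'(x))\chi(y/|I|)G_\sigma(x+iy)$, where $\chi$ is a cutoff. The boundary term is $\int(H\theta+i\pi\theta)\,d\sigma$.

For $\sigma$ supported in $K$, let $\|\sigma\|_*$ be its norm in the dual of $C^2(K)$. By (4.1), for a fixed bounded rectangle $\mathcal Q\subset\mathbb C_+$,
$$
\|\sigma\|_*\le C\iint_{\mathcal Q}y\,|G_\sigma(x+iy)|\,dx\,dy. \tag{4.2}
$$
We set
$$
\nu=N(\mathbb E\hat\mu-\mu_V),\qquad G=G_\nu=N(\mathbb Es_N-m_V),\qquad M=1+\|\nu\|_*.
$$
Then $B_N=\sup\eta|G|$, and $M\le C\log N$ by Theorem 1.3.

Theorem 1.1 and (4.2) show that, uniformly over all weights on $K$,
$$
\operatorname{Var}\sum_kf(\lambda_k)\le C\|f\|_{C^2}^2,\qquad\operatorname{Var}L_N(E+i\eta)\le C\log^2(2/\eta) \tag{4.3}
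$$
for $E\in K$ and $\eta\le1$. For the second bound, integrate $L_N'$ from $E+i$ down to $E+i\eta$.

A superscript $f$ will refer to the tilted weight $e^f\omega$. The derivative of $\mathbb E^{tf}\xi$ in $t$ is $\operatorname{Cov}^{tf}(\xi,\sum f(\lambda_k))$. Hence (4.3) gives
$$
\|\nu^f-\nu\|_*\le C\sup_{0\le t\le1}\Big(\operatorname{Var}^{tf}\sum_kf(\lambda_k)\Big)^{1/2}. \tag{4.4}
$$

### 4.2 The loop equation

Call a smooth function almost analytic if its $\bar\partial$ derivative vanishes to infinite order on $\mathbb R$. Its Taylor series at a real point $x_0$ then involves only powers of $z-x_0$. Fix an almost analytic extension of $V'$ to $\mathbb C$. Primes will denote derivatives in $E$.

The function $V'[x,z]$ is smooth on $\mathbb R\times\mathbb C$ and almost analytic in $z$. Indeed,
$$
V'[x,z]=\int_0^1\partial V'(z+t(x-z))\,dt+\frac{x-\bar z}{x-z}\int_0^1\bar\partial V'(z+t(x-z))\,dt,
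$$
and the last term vanishes to infinite order at $\eta=0$. In particular, the formula defining $Q$ extends it almost analytically.

Varying $\mu_V$ along $x\mapsto x+t\phi(x)$ gives
$$
\iint\phi[x,y]\,d\mu_Vd\mu_V=\int V'\phi\,d\mu_V. \tag{4.5}
$$
With $\phi(x)=(x-z)^{-1}$, this says that $F:=m_V+V'/2$ satisfies $F^2=Q$. Consequently $m_V$ is bounded, and the formulas for $\varrho_V$ and $\zeta'$ in the introduction hold. Near $\Omega$, the function $F=i\sqrt{-Q}$ is smooth up to the real axis, where it equals $i\pi\varrho_V$.

Let $\kappa=2/\beta-1$. For $\phi\in C^1(K)$ with $\phi(\pm b)=0$, integration by parts gives
$$
\mathbb E^f\Big[\iint\phi[x,y]\,d\hat\mu\,d\hat\mu-\int V'\phi\,d\hat\mu+\frac1N\int\Big(\kappa\phi'+\frac2\beta f'\phi\Big)d\hat\mu\Big]=0. \tag{4.6}
$$
We choose
$$
\phi_z(x)=\frac1{x-z}-\frac{x+z}{b^2-z^2},
$$
which vanishes at $\pm b$, and subtract (4.5). Omitting the superscript $f$ and writing $F_N=F+G/N$, we obtain
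$$
F_N^2-Q=\frac RN-\frac\kappa N\Big(F'+\frac{G'}N\Big)-\mathbb E(s_N-\mathbb Es_N)^2+\frac2{\beta N}\,\mathbb E\int f'\phi_z\,d\hat\mu, \tag{4.7}
$$
where
$$
R(z)=\kappa\Big(\frac{V''(z)}2-\frac1{b^2-z^2}\Big)-\int\Big(V'[x,z]-\frac{V'(x)(x+z)}{b^2-z^2}\Big)d\nu(x).
$$
On compact subsets of $\{|E|<b\}$, the function $R$ is almost analytic and real on $\mathbb R$. There $R$ and each of its derivatives are $O(1+\|\nu\|_*)$. By Theorem 1.1, the third term on the right of (4.7) is $O((N\eta)^{-2})$.

### 4.3 Moments in the bulk

**Proposition 4.1.** *Fix $n\ge1$, $\Gamma>0$ and a compact set $J\subset\Omega$. There are $\eta_J,C>0$ such that*
$$
|G(E+i\eta)|\le C(M+1/\eta)\qquad(E\in J,\ 1/N\le\eta\le\eta_J). \tag{4.8}
$$
*Moreover, for fixed $\eta_1\in(0,\eta_J]$, points $z_j=E_j+i/N$ with $E_j\in J$, and complex numbers $\gamma_j$ with $\gamma_*=\max|\gamma_j|\le\Gamma$,*
$$
\log\mathbb Ee^{\sum_j\operatorname{Re}[\gamma_jL_N(z_j)]}=-\frac1{2\beta}\sum_{j,l}\operatorname{Re}(\gamma_j\bar\gamma_l)\log|z_j-\bar z_l|+\sum_j\operatorname{Re}\big[\gamma_j\mathbb EL_N(E_j+i\eta_1)\big]+\mathcal E,
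$$
*where $|\mathcal E|\le\gamma_*(C\eta_1M+C(\eta_1))$.*

*Proof.* We let the height vary. For $1/N\le\eta\le\eta_J$, put $z_j=E_j+i\eta$, and let $\Lambda(\eta)$ be the corresponding left-hand side. Tilt by $f(x)=\sum_j\operatorname{Re}[\gamma_j\log(z_j-x)]$. Then
$$
\Lambda'(\eta)=\sum_j\operatorname{Re}[-i\gamma_jG^f(z_j)],\qquad f'(x)=\frac12\sum_l\Big(\frac{\gamma_l}{x-z_l}+\frac{\bar\gamma_l}{x-\bar z_l}\Big).
$$
By (4.3) and (4.4), $\|\nu^f\|_*\le CA$, where $A=M+\log(1/\eta)=O(\log N)$. We now omit the superscript $f$ and write $m=\mathbb Es_N$.

*First step: a bound on $G$.* Let $J'\subset\Omega$ be a compact neighborhood of $J$. Put $\mathcal R=J'+i[\eta/2,2\eta]$ and $m_*=\sup_{\mathcal R}|m|$. For $w\in\mathcal R$,
$$
|m'(w)|\le\mathbb E\int\frac{d\hat\mu(x)}{|x-w|^2}\le\frac{2m_*}\eta.
$$
By the Cauchy–Schwarz inequality, $|\mathbb E\int f'(x)(x-w)^{-1}d\hat\mu|\le Cm_*/\eta$. Also $\mathbb E\int f'(x)(x+w)\,d\hat\mu=O(1+m_*)$, because $(x+w)/(x-z_l)=1+(z_l+w)/(x-z_l)$. Since $F'+G'/N=m'+V''/2$, equation (4.7) gives
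$$
|F_N^2-Q|\le\frac CN\Big(A+\frac{1+m_*}\eta\Big)\quad\text{on }\mathcal R.
$$
Thus $m_*^2\le C(1+m_*)$, and $m_*\le C$.

Next, $\operatorname{Im}(F_N+F)\ge\operatorname{Im}m_V-C\eta\ge c$ if $\eta_J$ is small. Dividing by $F_N+F$, we get $|G|\le C(A+1/\eta)$ on $\mathcal R$. The case $f=0$ is (4.8). Cauchy's estimate also gives $|G'|\le C(A+1/\eta)/\eta$ within distance $\eta/4$ of each $z_j$.

*Second step: the leading term.* Put $e=A+1/(N\eta^2)$. By the first step, $G^2/N$, $G'/N$ and $G/(N\eta)$ are all $O(e)$ near the points $z_j$. Since $m=m_V+G/N$, and $m_V$ is Lipschitz up to the axis near $J$, it follows that
$$
m[z_j,z_l]=O(e),\qquad\frac{m(z_j)-\overline{m(z_l)}}{z_j-\bar z_l}=\frac{2F(z_j)}{z_j-\bar z_l}+O(e).
$$
Here we used $m_V(z_j)-\overline{m_V(z_l)}=2F(z_j)+O(|z_j-\bar z_l|)$. Partial fractions then give
$$
\mathbb E\int f'\phi_{z_j}\,d\hat\mu=F(z_j)\sum_l\frac{\bar\gamma_l}{z_j-\bar z_l}+O(e).
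$$
The left side of (4.7) is $2FG/N+G^2/N^2$, and $|F|\ge c$. We conclude that
$$
G(z_j)=\frac1\beta\sum_l\frac{\bar\gamma_l}{z_j-\bar z_l}+O(e).
$$

*Third step: integration.* We have shown that
$$
\frac d{d\eta}\Big(\Lambda(\eta)+\frac1{2\beta}\operatorname{Re}\sum_{j,l}\gamma_j\bar\gamma_l\log(z_j-\bar z_l)\Big)=O(\gamma_*e).
$$
The integral of $e$ over $[1/N,\eta_1]$ is at most $\eta_1M+C$. The imaginary parts of the logarithms are bounded. Finally, (4.3) holds under every tilt, so $\Lambda(\eta_1)$ differs from $\sum_j\operatorname{Re}[\gamma_j\mathbb EL_N(E_j+i\eta_1)]$ by at most $C(\eta_1)\gamma_*^2$. ∎

### 4.4 Comparing two parts of the bulk

**Lemma 4.2.** *Let $J\subset\Omega$ be compact. Let $T$ be monic of degree $N-1$ or $N$, with zeros in $K$, and put $v=|T|^\beta e^{-\beta NU}$. Then, for $x\in J$,*
$$
c\,v(x)\le v(x+i/N)\le C\int_SP_{1/N}(x-y)v(y)\,dy+Ce^{-N}.
$$

*Proof.* The first inequality holds because $|T(x)|\le|T(x+i/N)|$ and $|\nabla U|=|m_V|\le C$.

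For the second, $\log v(x+i/N)$ is the Poisson integral of $\log v$. We have $\log v\le CN$ on $\mathbb R$, and $\mathbb R\setminus S$ has Poisson mass $O(1/N)$. Replacing $v$ by $e^{-N}$ outside $S$ therefore lowers the Poisson integral by at most $C$. Now apply Jensen's inequality. ∎

On $S$, the density $\varrho_N$ of $\mathbb E\hat\mu$ is the expectation of $v/\int_K|p_1W|^\beta$, where $v$ corresponds to $T=p_1$. By (3.3), the denominator is at least $N^{-C}$. Lemma 4.2 and (4.8) thus give the Wegner estimate
$$
\varrho_N(x)\le C\operatorname{Im}\mathbb Es_N(x+i/N)+o(1)\le C\qquad(x\in J). \tag{4.9}
$$

**Proposition 4.3.** *Let $\Psi(z)=\mathbb Ee^{\beta\operatorname{Re}L_N(z)}$. For any two nondegenerate compact intervals $J_1,J_2\subset\Omega$,*
$$
\int_{J_1}\Psi(x+i/N)\,dx\le C\int_{J_2}\Psi(x+i/N)\,dx.
$$

*Proof.* Let $\varrho^+$ be the one-point probability density of $N+1$ particles with the same weight $W^\beta\mathbf 1_Kdx$. On $S$, it is a constant multiple of $\Psi$.

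This system is the $(N+1)$-particle ensemble for $V$, tilted by $f=\beta V/2$. By (4.3), (4.4) and Theorem 1.3, $\varrho^+$ converges weakly to $\mu_V$. Hence $\int_S\Psi\le C\int_{J_2}\Psi$.

Taking expectations in Lemma 4.2, with $T=p$, we get
$$
\int_{J_1}\Psi(x+i/N)\,dx\le C\int_S\Psi+Ce^{-N}\le C\int_{J_2}\Psi(x+i/N)\,dx+Ce^{-N}.
$$
The last term is negligible, since Proposition 4.1 gives $\Psi(x+i/N)\ge N^{-C}$ on $J_2$. ∎

## 5. Proof of the optimal local law

Assume (A1) and (A2). The set $\mathcal Z$ of zeros of $Q$ in $\{\zeta=0\}$ is finite. So $\Omega$ is a finite union of open intervals, $S=\overline\Omega$, and $\{\zeta=0\}=\Omega\cup\mathcal Z$. At a point of $\mathcal Z\setminus S$, the function $\zeta$ vanishes to finite order, because $Q=(\zeta')^2$ nearby.

### 5.1 Particles outside the support

**Lemma 5.1.** *For each $\delta>0$, we have $\mathbb E\#\{k:\operatorname{dist}(\lambda_k,S)\ge\delta\}\le C(\delta)$.*

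*Proof.* It suffices to bound this number on the event of Proposition 3.1, with $D=2$. On that event, each particle in question lies within $r=N^{-c}$ of a point of $\mathcal Z\setminus S$. We take $c$ small enough that $r\ge\eta_0$.

Let $x_0$ be such a point, and let $n$ be the number of particles within $r$ of it. Choose a fixed smooth $\chi$ that vanishes near $x_0$ and equals $1$ outside a small neighborhood of $x_0$. Then
$$
-C\log N\le\operatorname{Re}L_N(x_0+ir)\le n\log(2r)+N\int\chi(x)\log|x_0+ir-x|\,d(\hat\mu-\mu_V)(x).
$$
By (4.2) and the proof of Theorem 1.3, the last term is $O(\log N)$ on our event. Hence $n\le C$. ∎

### 5.2 Stability of the quadratic equation

**Lemma 5.2.** *Let $\Pi(w)=aw^k+\sum_{j<k/2-1}c_jw^j$ be a real polynomial with $a\ne0$. If $\Pi$ has no simple non-real zero, then all the $c_j$ vanish.*

*Proof.* Suppose that some $c_j$ is nonzero. Dividing by a power of $w$ preserves the hypotheses, so we may assume $\Pi(0)\ne0$. The polynomial $\tilde\Pi=w\Pi'-k\Pi$ is then nonzero and has degree less than $k/2-1$.

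A non-real zero of $\Pi$ of multiplicity $m\ge2$ is a zero of $\tilde\Pi$ of multiplicity at least $m-1\ge m/2$. Let $\Pi$ have $k_r$ real zeros, counted with multiplicity. Since $(w^{-k}\Pi)'=w^{-k-1}\tilde\Pi$, Rolle's theorem on each half-line gives at least $(k_r-2)_+\ge k_r/2-1$ real zeros of $\tilde\Pi$. In total $\tilde\Pi$ has at least $k/2-1$ zeros, a contradiction. ∎

**Proposition 5.3.** *We have $B_N\le CM$.*

*Proof.* Put $\varepsilon=(M+\sqrt{B_N})/N$, which tends to $0$. It is enough to prove
$$
|G(z)|\le CN\varepsilon/\eta\qquad(z\in\mathbb C_+), \tag{5.1}
$$
since this gives $B_N\le C(M+\sqrt{B_N})$.

Suppose first that $\operatorname{dist}(z,S)\ge\delta$. Split $\nu$ with a smooth cutoff equal to $1$ near $S$ and supported within $\delta/2$ of $S$. The part near $S$ contributes at most $CM/(1+|z|)$ to $G(z)$. By Lemma 5.1, the other part contributes at most $C/\eta$.

By compactness, it remains to prove (5.1) in a small half-disc around each point of $S$. Translate this point to $0$, and let $k\ge0$ be the order of vanishing of $Q$ there. For $|z|\le\delta$ we have
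$$
|F|\asymp|z|^{k/2},\qquad|F'|=\frac{|Q'|}{2|F|}\le\frac{C|F|}\eta,\qquad|G'|\le\frac{CB_N}{\eta^2}.
$$
Use (4.7) with $f=0$, and Taylor expand $R$ at $0$. This gives
$$
F_N^2=Q+\varepsilon\sum_{j<k/2-1}a_jz^j+O\Big(\frac{\varepsilon|z|^{k/2}}\eta+\frac{\varepsilon^2}{\eta^2}\Big), \tag{5.2}
$$
where the $a_j$ are real and bounded in $N$.

*First step: the sum can be absorbed in the error.* The sum is empty if $k\le2$. Otherwise define
$$
r_*=\varepsilon^{2/(k+2)},\qquad r=\max_j|\varepsilon a_j|^{1/(k-j)}.
$$
Both tend to $0$. Suppose that $r/r_*\to\infty$ along a subsequence. Put $z=rw$ and divide (5.2) by $r^k$. Since $\varepsilon r^{-k/2-1}\to0$, along a further subsequence
$$
\big(r^{-k/2}F_N(rw)\big)^2\longrightarrow\Pi(w)=aw^k+\sum_{j<k/2-1}c_jw^j
$$
locally uniformly in $\mathbb C_+$. Here $a\ne0$, the $c_j$ are real, and $\max|c_j|=1$.

Replacing $V'$ by its Taylor polynomial of degree $k$ changes $r^{-k/2}F_N(rw)$ by $o(1)$ and makes it holomorphic. By Montel's theorem, $\Pi$ has a holomorphic square root in $\mathbb C_+$. Its non-real zeros therefore have even multiplicity, which contradicts Lemma 5.2.

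So $r\le Cr_*$. Writing $t=|z|/r_*$, we deduce
$$
|\varepsilon a_jz^j|\le Cr_*^kt^j\le Cr_*^k(t^{k/2-1}+t^{-2})=C\big(\varepsilon|z|^{k/2-1}+\varepsilon^2|z|^{-2}\big).
$$
Since $|z|\ge\eta$, equation (5.2) becomes
$$
|F_N-F|\,|F_N+F|\le C\frac\varepsilon\eta\Big(|F|+\frac\varepsilon\eta\Big).
$$
The larger of the two factors is at least $|F|$. Hence $\min_\pm|F_N\pm F|\le C_1\varepsilon/\eta$.

*Second step: the choice of root.* Let
$$
\mathcal O=\{z\in\mathbb C_+:|z|\le\delta,\ \eta|z|^{k/2}\ge C_2\varepsilon\},
$$
with $C_2$ so large that $|F|>C_1\varepsilon/\eta$ on $\mathcal O$. At each point of $\mathcal O$, exactly one of the two inequalities $|F_N\pm F|\le C_1\varepsilon/\eta$ holds.

The set $\mathcal O$ is connected: one can move radially to $|z|=\delta$, then along the arc to $i\delta$. At $i\delta$ we have $F_N-F\to0$. So $|F_N-F|\le C_1\varepsilon/\eta$ throughout $\mathcal O$.

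In the rest of the half-disc, $|F|\le C\varepsilon/\eta$, so $|F_N-F|\le\min_\pm|F_N\pm F|+2|F|\le C\varepsilon/\eta$. This proves (5.1). ∎

### 5.3 Conclusion

**Proposition 5.4.** *The sequence $M$ is bounded.*

*Proof.* Suppose that $M\to\infty$ along a subsequence. We may assume that $\nu/M$ converges weakly-∗ in the dual of $C^2(K)$. The limit has total mass zero, and it is supported in $S$ by Lemma 5.1. Let $g$ be its Stieltjes transform and $\varphi$ its logarithmic potential.

Locally uniformly in $\mathbb C_+$, we have $G/M\to g$ and $\mathbb E\operatorname{Re}L_N/M\to\varphi$. The function $\varphi$ is harmonic outside $S$ and vanishes at infinity, and $g=-(\partial_x-i\partial_y)\varphi$. Proposition 5.3 gives $|g|\le C/|\eta|$. We will show that $g=0$.

*First step: $\varphi$ is constant on $\Omega$.* By (4.8), $g$ is bounded near compact subsets of $\Omega$, so $\varphi$ extends continuously to $\Omega$. Let $J_1,J_2\subset\Omega$ be nondegenerate compact intervals. Proposition 4.1, with $n=1$ and $\gamma_1=\beta$, gives
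$$
\log\Psi(x+i/N)=\frac\beta2\log N+\beta\,\mathbb E\operatorname{Re}L_N(x+i\eta_1)+O(\eta_1M+C(\eta_1))
$$
on $J_1\cup J_2$. Insert this into Proposition 4.3, take logarithms, divide by $M$, and let $N\to\infty$. We obtain
$$
\min_{x\in J_1}\varphi(x+i\eta_1)\le\max_{x\in J_2}\varphi(x+i\eta_1)+C\eta_1.
$$
Let $\eta_1\to0$, and then shrink $J_1$ and $J_2$ to points. This gives $\varphi(x_1)\le\varphi(x_2)$ for all $x_1,x_2\in\Omega$.

*Second step: $\varphi$ is bounded.* By Schwarz reflection, $g|_{\mathbb C_+}$ continues analytically across $\Omega$, with purely imaginary values there. It is real on $\mathbb R\setminus S$. Hence $g^2$ extends holomorphically to $\mathbb C\setminus\mathcal Z$.

Let $x_0\in\mathcal Z\cap S$. Apply the sub-mean value inequality to $\log|g^2|$ on the disc of radius $|z-x_0|/2$ around $z$. Together with $|g|\le C/|\eta|$, it gives $|g(z)|\le C/|z-x_0|$. So $g^2$ has a pole of order at most two at $x_0$.

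If the order is less than two, then $|g|\le C|z-x_0|^{-1/2}$, and $\varphi$ is bounded near $x_0$. If the order is two, then $g=a/(z-x_0)+O(1)$ in $\mathbb C_+$. The constant $a$ is purely imaginary, because $x_0$ is an endpoint of a component of $\Omega$. Then $\varphi=-\operatorname{Re}[a\log(z-x_0)]+O(1)$ is again bounded.

*Third step.* The function $\varphi$ is bounded and harmonic outside $S$, and has the same boundary value at all but finitely many points. It is therefore constant, and $g=0$. Since $\eta|G|/M\le C$, dominated convergence in (4.2) gives $\|\nu\|_*/M\to0$. This contradicts $M=1+\|\nu\|_*\to\infty$. ∎

*Proof of Theorem 1.2.* Propositions 5.3 and 5.4 bound $B_N$ for large $N$, in the confined model and hence in the original one. For the remaining values of $N$, use $B_N\le2N$. Theorem 1.1, applied to the original model, completes the proof. ∎

## 6. Consequences of the local law

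Let $\Phi(t)=\log(1-i/t)+i/(t-i)$. This function is integrable on $\mathbb R$, with $|\Phi(t)|\le C/t^2$ for $|t|\ge1$ and $|\operatorname{Im}\Phi(t)|\le C/(1+t^2)$ for all $t\neq0$. Since $\varrho_V$ is bounded, for each $E$ we have almost surely
$$
L_N(E+i/N)-L_N(E)=-i(s_N-m_V)(E+i/N)+\sum_k\Phi(N(\lambda_k-E))+O(1). \tag{6.1}
$$

### 6.1 Rigidity

*Proof of Corollary 1.5.* The quantity inside the supremum equals $|\operatorname{Im}L_N(E)|/\pi$. By monotonicity and the boundedness of $\varrho_V$, it suffices to bound it on a grid in $K$ of spacing $1/N$.

The imaginary part of the sum in (6.1) is $O(\operatorname{Im}s_N(E+i/N))$. So, on the event of Theorem 1.3, $\operatorname{Im}(L_N(E+i/N)-L_N(E))=O(\log N)$. On the same event, $L_N(E+i)=O(\log N)$ by (4.2).

It remains to bound $\xi=\operatorname{Im}(L_N(E+i)-L_N(E+i/N))$. Its mean is at most $B_N\log N=O(\log N)$ in absolute value. By (2.3) with $\gamma=\pm i$, we have $|\xi-\mathbb E\xi|\le C\log N$ with probability at least $1-N^{-D-2}$. A union bound finishes the proof. ∎

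### 6.2 Central limit theorem

*Proof of Theorem 1.6.* Fix real numbers $t_j,t_j'$. Apply Proposition 4.1 with $\eta_1=\eta_J$ and $\gamma_j=\sqrt{\beta/\log N}\,(t_j-it_j')$. Since $M$ is bounded, both $\mathcal E$ and the terms involving $\mathbb EL_N(E_j+i\eta_1)$ tend to zero. The logarithm of the Laplace transform thus converges to
$$
\frac12\sum_{j,l}(t_jt_l+t_j't_l')\,a_{jl}.
$$
This proves the theorem with $L_N(E_j+i/N)$ in place of $L_N(E_j)$. By Theorem 1.2 and the Wegner estimate (4.9), the right side of (6.1) is bounded in $L^1$. The result follows. ∎

## 7. Zeros of infinite order

We now prove Theorem 1.4. Write $U^\sigma(z)=\int\log|z-x|\,d\sigma(x)$. Both examples have the form $V=2U^\mu+2\zeta$. Here $\mu$ is a probability measure with a smooth, compactly supported density, and $\zeta\ge0$ is smooth, vanishes on $\operatorname{supp}\mu$, and equals $x^2$ for large $|x|$. Such a $V$ is smooth and satisfies (A1). The Euler–Lagrange characterization gives $\mu_V=\mu$.

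### 7.1 The case $\beta\ne2$

Let the density $\varrho$ of $\mu$ equal $e^{-1/x}$ for small $x>0$. Fix a smooth nonzero $\theta\ge0$ supported in $(1,2)$, and put
$$
r=4/\log N,\qquad\theta_r=\theta(\cdot/r),\qquad\phi=\theta_r/\varrho.
$$
For large $N$ we have $\|\phi\|_{C^5}\le N^{1/2}$. Since $V'=2H\varrho$ on the support of $\phi$,
$$
2\int\phi[x,y]\varrho(y)\,dy-V'(x)\phi(x)=-2H\theta_r(x).
$$
Let $\sigma=N(\hat\mu-\mu_V)$. Subtracting (4.5) from (4.6), with $f=0$, gives
$$
2\int H\theta_r\,d\nu=\kappa\int\phi'\varrho+\frac1N\Big(\mathbb E\iint\phi[x,y]\,d\sigma\,d\sigma+\kappa\int\phi'\,d\nu\Big).
$$
The bracket is at most $C\|\phi\|_{C^5}(1+\mathbb E\|\sigma\|_*^2)$ in absolute value. This is $O(N^{1/2}\log^2N)$, by Theorem 1.3 and (4.2). Moreover,
$$
\int\phi'\varrho=-\int\theta_r(x)\,x^{-2}\,dx=-c\log N.
$$
By (4.1), the left side is $O(B_N)$. Since $\kappa\ne0$, we conclude that $B_N\ge c\log N$.

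### 7.2 The case $\beta=2$

The idea is to create many tiny cuts. Each carries equilibrium mass $1/(3N)$, but is too narrow to hold a particle.

*The construction.* Let $I_k=[4^{-k},2\cdot4^{-k}]$ for $k\ge1$. Let $0\le\chi_k\le1$ be rescaled copies of one smooth bump, supported in the interior of $I_k$ and equal to $1$ on its middle third. Pick distinct points $t_{k,1},\dots,t_{k,k}$ inside this middle third. Let $\theta$ be a smooth probability density that is positive exactly on $(-1,1)$.

Starting from $N_0=2$, we choose inductively a small $\varepsilon_k$, then a function $\zeta_k$, then a large $N_k>N_{k-1}$. Put
$$
d\sigma_k=\frac1{3N_k}\sum_{j=1}^k\frac1{\varepsilon_k}\theta\Big(\frac{x-t_{k,j}}{\varepsilon_k}\Big)dx,
$$
and impose the following conditions.

- The smooth function $\zeta_k\ge0$ is supported in $I_k$, and $\|\zeta_k\|_{C^k}\le2^{-k}$. Its zero set in the interior of $I_k$ is $\operatorname{supp}\sigma_k$.
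- The density of $\sigma_k$ has $C^k$ norm at most $2^{-k}$, and the mass of $\sigma_k$ is at most $2^{-k}/N_{k-1}$.

Let $\mu=a\,\theta(x+2)\,dx+\sum_k\sigma_k$, with $a$ chosen so that the total mass is $1$. Let $\zeta=\sum_k\zeta_k$ on $[-3,1]$.

*The expected density on $I_k$.* Take $N=N_k$, and put
$$
S_k=[-3,-1]\cup\bigcup_{l<k}\operatorname{supp}\sigma_l,\qquad\tau=N\sum_{l\ge k}\sigma_l.
$$
The mass of $\tau$ is at most $k+1$. Constants $C_k$ below depend only on $k$ and $S_k$.

For a nonzero polynomial $T$ of degree less than $N$, the function $u=\log|T|-NU^\mu+U^\tau$ is subharmonic outside $S_k$. It is at most $(k+1)\log|z|+O(1)$ at infinity, and $e^{2u}\le C_k|T|^2e^{-NV}$ on $S_k$.

For $x\in I_k$, let $\omega_x$ be the density of the harmonic measure on $S_k$ seen from $x$. Since $S_k$ is a finite union of intervals, $\omega_x$ has at worst inverse square root singularities, and $\int\omega_x\log\omega_x\le C_k$. The maximum principle and Jensen's inequality give
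$$
2u(x)\le C_k+\int2u\,\omega_x\le C_k+\log\int|T|^2e^{-NV}.
$$
For $\beta=2$, the Christoffel formula for the mean density of particles is
$$
N\varrho_N(x)=\sup_T\frac{|T(x)|^2e^{-NV(x)}}{\int|T|^2e^{-NV}}.
$$
Since $U^{\theta\,dx}(x)\ge\log|x|-C$, we obtain, on $I_k$,
$$
N\varrho_N(x)\le C_ke^{-2U^\tau(x)-2N\zeta_k(x)}\le C_ke^{-2N\zeta_k(x)}\prod_{j=1}^k|x-t_{k,j}|^{-2/3}.
$$

*Conclusion.* The product is integrable. As $N\to\infty$, the integral of the right side against $\chi_k$ therefore has a limit at most $C_k\varepsilon_k^{1/3}$. Choosing $\varepsilon_k$ small and then $N_k$ large, we can ensure that $\int\chi_kN\varrho_N\le1$.

On the other hand, $N\int\chi_k\,d\mu=k/3$. So $|\int\chi_k\,d\nu|\ge k/3-1$, and (4.1) gives $B_{N_k}\ge c(k/3-1)$ with $c$ independent of $k$. This completes the proof of Theorem 1.4. ∎
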